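\documentclass{amsart}
\usepackage{amssymb,amscd}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Langlands duality for real flag manifolds and the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
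\keywords{Real flag manifold, Langlands dual group, Koszul duality, Toda lattice, mirror symmetry, inverse eigenvalue problem}
\maketitle
\tableofcontents

\section{Introduction}

This article proves that the real flag manifolds of two Langlands dual groups carry equivalent categories of sheaves. The equivalence explains why the Toda lattice of one group detects the topology of the other. Let $G$ be the group of real points of a split connected reductive group, and $\check G$ that of the split group with the dual root datum. We write $G=KAN$ for an Iwasawa decomposition, $B=MAN$ for the Borel subgroup, and $\B=G/B=K/M$ for the real flag manifold. The group $M$ is finite. Objects attached to $\check G$ carry a check, and all coefficients lie in a field $k$ of characteristic different from $2$.

Casian and Kodama \cite{CK} found that the blow-ups of the Toda lattice of $\mathfrak g$ determine the graph of incidence numbers of $\check\B$. In their dictionary, a choice of signs for the Toda variables $a_i$ becomes a local system on $\check\B$. Their proof compares the sign rule of the Toda flow with the incidence numbers of \cite{Koc,CS}. It does not transport any geometric object from one group to the other, and they call the dictionary partial. The cellular complexes of real flag manifolds and of $K$ are now much better understood (see \cite{HMW,LL} and the references there), but that work treats one group at a time.

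We turn the dictionary into a functor. Let $\HH(G)$ be the constructible derived category of $AN\backslash G/AN$, that is, of sheaves on $K$ constant along the Bruhat cells. Let $\HH^{\rm eq}(\check G)$ be the constructible derived category of $\check B\backslash\check G/\check B$. Both are monoidal under convolution. Our main result is the following; precise definitions are in Section \ref{prelim}.

\begin{Theorem}\label{main}
There is a monoidal equivalence of triangulated categories
\[
\Phi:\HH(G)\longrightarrow\HH^{\rm eq}(\check G)
\]
which takes standard objects to standard objects and costandard objects to costandard objects. For $w$ in the Weyl group, the stalk of $\Phi(F)$ on the stratum $w$ is the sum of the stalks of $F$ on the cells of $K$ lying over $w$.
\end{Theorem}

For complex flag varieties, Langlands dual groups are related by Koszul duality \cite{So,BGS,BY}. That duality needs an extra grading by weights, or $K$-motives on one side \cite{Eb}. Theorem \ref{main} is its analogue for real points. It involves only ordinary sheaves on compact manifolds, and it preserves cohomological degrees. Let $\mathcal D(\B)$ be the Bruhat-constructible derived category of $\B$. Let $R_{v,w}\subset\B$ be the intersection of the Bruhat cell $w$ with the opposite cell $v$.

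\begin{Theorem}\label{flags}
There is an equivalence $\mathcal D(\B)\simeq\mathcal D(\check\B)$ which matches the standard objects of the cells $w$ and $w^{-1}$. It turns translation by $m\in M$ into tensor product with the local system on $\check\B$ given by $m\in\Hom(\check M,\pm1)$. Moreover, for all $v$ and $w$,
\[
H_*(R_{v,w};k)\cong H_*(\check R_{v,w};k).
\]
\end{Theorem}

Connected components of such intersections were counted in \cite{Ze,GSV}, and homotopy types were studied in \cite{AS}. To our knowledge their higher homology has not been compared for dual groups before.

We return to the Toda lattice, and take $G$ adjoint. Fix non-zero real values $a=(a_1,\dots,a_l)$ of the Toda variables and a real spectrum $\lambda$. The corresponding points of the real isospectral manifold are the critical points of the Givental--Rietsch potential $\F_{a,\lambda}$ \cite{Gi,Ri} on the real variety $R=R_{1,w_*}$, where $w_*$ is the longest element. We show that the sheaves which govern this potential are carried by $\Phi$ to the constant sheaf on $\check K$. This gives a mirror theorem over the real numbers, proved in Section \ref{toda}.

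\begin{Theorem}\label{mirror}
Let $G$ be adjoint, $a\in(\R^*)^l$ and $\lambda\in\mathfrak h$. For $c\gg0$,
\[
H_*(R,\{\F_{a,\lambda}<-c\};k)\cong
\begin{cases}H_*(\check K;k)&\text{if all }a_i<0,\\ 0&\text{otherwise.}\end{cases}
\]
If all $a_i<0$, there are at least $2^g$ real Jacobi elements with off-diagonal part $a$ and spectrum $\lambda$, counted with multiplicity, where $g={\rm rank}(\check K)$. When they are all simple, at least $\dim H_j(\check K;k)$ of them have Morse index $j$.
\end{Theorem}

For example, prescribe the real eigenvalues and the real off-diagonal entries of an $n\times n$ tridiagonal matrix, with opposite entries of opposite signs. There are $n!$ complex solutions for the diagonal \cite{Fr}. Counted with multiplicity, at least $2^{\lfloor n/2\rfloor}$ of them are real, and this is sharp (Example \ref{sharp}). A count with signs gives no bound, since $\check K$ has Euler characteristic zero. The number $2^g$ appears in \cite{CK} as an experimental count of the components of the isospectral manifold on which all $a_i<0$. Theorem \ref{mirror} gives it a meaning in every fibre of the map $a$.

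\smallskip
The case $\mathfrak g=\mathfrak{sl}(2;\R)$ shows the mechanism. Here $\B$ is a circle, cut into a point and an interval. A constructible sheaf is a pair of linear maps $f_+,f_-:V_0\to V_1$, one for each way of leaving the point. The reflection of the circle interchanges $f_+$ and $f_-$, while tensoring with the M\"obius local system changes the sign of $f_-$. Up to orientations, the equivalence is
\[
(f_+,f_-)\longmapsto(f_++f_-,\ f_+-f_-),
\]
and it exchanges these two operations. It takes the sheaf $(1,0)$, whose sections leave the point in one direction only, to the constant sheaf $(1,1)$.

On the Toda side the isospectral curve is $b^2+a=\lambda^2$. In a suitable normalization
\[
R=\R^*,\qquad \F_{a,\lambda}(x)=x-\frac ax-2\lambda\log|x|,
\]
and the critical points are $x=\lambda+b$. For $a<0$ there is always one minimum and one maximum, as on the circle $\check K=SO(2)$. For $a>0$ the two critical points can cancel.

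The content of Theorem \ref{main} is that this change of basis, made for every simple root, extends coherently over all Schubert varieties. The reason is that the homology of $R_{v,w}$ lies below its middle dimension, which removes all obstructions beyond rank two.

\section{Preliminaries and notation}\label{prelim}

\subsection{The group $G$ and the cells of $K$}
Fix a pinning, with simple roots $\alpha_1,\dots,\alpha_l$ and maps $\varphi_i:SL(2;\R)\to G$, and choose $K$ containing all $\varphi_i(SO(2))$. Put
\[
r_i(\theta)=\varphi_i\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix},\qquad
\dot s_i=r_i(\pi/2),\qquad z_i=r_i(\pi)\in M.
\]
Then $mr_i(\theta)m^{-1}=r_i(\alpha_i(m)\theta)$ for $m\in M$. The $\dot s_i$ satisfy the braid relations, so reduced words define lifts $\dot w$ of the elements of the Weyl group $W$. Every $x\in\tilde W:=N_K(A)$ is uniquely of the form $m\dot w$. We set $\bar x=w$ and $l(x)=l(w)$. A \emph{letter} is an element of $\tilde W$ of length one. A sequence in $\tilde W$ is \emph{reduced} if the length of its product is the sum of its lengths.

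The orbits of $N$ on $G/AN\cong K$ are cells $C_x\cong\R^{l(x)}$, indexed by $x\in\tilde W$. We have $C_{\dot s_i}=r_i((0,\pi))$ and $C_x^{-1}=C_{x^{-1}}$. If $(x,y)$ is reduced, multiplication is a diffeomorphism $C_x\times C_y\to C_{xy}$.

The duality of root data gives a perfect $W$-invariant pairing $M\times\check M\to\{\pm1\}$ with
\[
\langle m,\check z_i\rangle=\alpha_i(m),\qquad \langle z_i,\check m\rangle=\check\alpha_i(\check m).
\]

\subsection{Two convolution categories}
All functors on sheaves are derived. We use base change and the K\"unneth formula for semialgebraically constructible sheaves \cite{KS}. Let $\HH(G)$ consist of the bounded complexes on $K$ whose cohomology sheaves are constant of finite rank on each cell. The product $F*F'$ is the direct image of $F\boxtimes F'$ under multiplication. Let $j_x:C_x\to K$ be the inclusion and $\omega$ the dualizing complex. The \emph{standard} and \emph{costandard} objects are
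\[
\Delta_x=j_{x!}\,\omega_{C_x},\qquad \nabla_x=j_{x*}\,\omega_{C_x}.
\]
Canonically $R\Gamma(K,\Delta_x)=k$. The object $\Lambda=\bigoplus_{m\in M}\Delta_m$ is an algebra, and $\mathcal D(\B)$ is its category of right modules.

Since $\check A\check N$ is contractible, $\HH^{\rm eq}(\check G)$ is the category of $\check M\times\check M$-equivariant objects of $\HH(\check G)$. These are the $\check\Lambda$-bimodules, and their product is $\otimes_{\check\Lambda}$. The order of $\check M$ is invertible in $k$. Hence bimodule morphisms are just invariant morphisms, and $X\otimes_{\check\Lambda}X'$ is a direct summand of $X*X'$.

The bimodule $D_w=\Delta_{\dot w}*\check\Lambda$ is the sum of the standard objects of all cells of $\check K$ over $w$. For $x=m\dot w$ in the group $\tilde W$ \emph{of $G$}, define
\[
\check\Delta_x=D_w\ \text{ with its left $\check M$-action multiplied by }\langle m,\cdot\rangle .
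\]
Define $\check\nabla_x$ in the same way from $\nabla_{\dot w}$. By adjunction, for $F\in\HH(G)$ and $X\in\HH^{\rm eq}(\check G)$,
\begin{equation}\label{stalk}
\Hom^*(F,\nabla_x)\cong F_x^\vee[l(x)],\qquad
\bigoplus_{m\in M}\Hom^*(X,\check\nabla_{m\dot w})\cong X_{\dot w}^\vee[l(w)].
\end{equation}
The last sum is the isotypic decomposition under the stabilizer of $\dot w$ in $\check M\times\check M$, which is a copy of $\check M$.

\subsection{The Toda lattice and its potential}\label{pot}
Here $G$ is adjoint. Let $\mathfrak h={\rm Lie}(A)$, let $N^*$ be opposite to $N$, and let $(\,,)$ be the Killing form. Put $e=\sum e_{\alpha_i}$ and $f_a=\sum a_ie_{-\alpha_i}$. The Toda lattice is a flow on the \emph{Jacobi elements}
\[
L=e+b+f_a,\qquad b\in\mathfrak h,
\]
which preserves the Chevalley invariants $I_1,\dots,I_l$. We say that $L$ has spectrum $\lambda\in\mathfrak h$ if
\begin{equation}\label{iso}
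I_j(e+b+f_a)=I_j(\lambda),\qquad j=1,\dots,l .
\end{equation}
The leading terms in $b$ are the basic $W$-invariants. So for fixed $a$ and $\lambda$ there are $|W|$ complex solutions $b$, counted with multiplicity.

A point of $R$ is uniquely written as $x=u\dot w_*B=vB$ with $u\in N$ and $v\in N^*$. Define $h(x)\in\mathfrak h$ by $v^{-1}u\dot w_*\in M\exp(h(x))N$. The real form of the potential of \cite{Gi,Ri} is
\[
\F_{a,\lambda}=\xi_a+\zeta-(\lambda,h),\qquad \xi_a=(f_a,\log u),\quad \zeta=-(e,\log v).
\]
Note that $\xi_a$ and $\zeta$ are additive characters of $N$ and $N^*$.

\section{Bruhat categories}\label{bruhat}

The proofs go through the following steps.
\begin{enumerate}
\item List some relations of rank at most two, and call a category satisfying them a Bruhat category (Definition \ref{def}).
\item Deduce vanishing results from these relations (Proposition \ref{vanish}).
\item Check that $\HH(G)$ and $\HH^{\rm eq}(\check G)$ satisfy the same relations (Section \ref{check}).
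\item Prove that the relations determine the category (Theorem \ref{unique}, proved in Section \ref{proof}).
\item Express the homology of the potential as a stalk of a convolution, and apply $\Phi$ (Section \ref{toda}).
\end{enumerate}

We work with $k$-linear stable $\infty$-categories and exact $k$-linear functors. Equalities of morphisms are meant in the homotopy category. The monoidal product is written by juxtaposition, and an object also denotes its identity morphism.

\begin{Definition}\label{def}
A \emph{Bruhat category} for $\tilde W$ is a monoidal category $\C$ with morphisms $\Delta_x\to\nabla_x$ for $x\in\tilde W$, isomorphisms $\Delta_x\Delta_y\cong\Delta_{xy}$ for reduced $(x,y)$, and morphisms $p_i^\pm:\one\to\Delta_{\dot s_i^{\pm1}}$, subject to the conditions below. We write $\partial_x$ for the fibre of $\Delta_x\to\nabla_x$, and $\C_{<n}$ for the subcategory generated under shifts and cones by the $\Delta_x$ with $l(x)<n$.
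\begin{enumerate}
\item[(C1)] The $\Delta_x$ generate $\C$, and $\partial_x\in\C_{<l(x)}$. The space $\Hom^*(\Delta_x,\nabla_y)$ is zero for $x\ne y$, and has the given morphism as a basis for $x=y$.
\item[(C2)] $\Delta_1=\one$. The isomorphisms $\Delta_x\Delta_y\cong\Delta_{xy}$ are unital and associative. Each extends to an isomorphism from the arrow $\Delta_x\Delta_y\to\nabla_x\nabla_y$ to the arrow $\Delta_{xy}\to\nabla_{xy}$.
\item[(C3)] $\Delta_m\,p_i^\pm=p_i^{\pm\alpha_i(m)}\Delta_m$ for $m\in M$.
\item[(C4)] For each $i$ (omitted from the notation), $p^\pm\Delta_{\dot s}=\Delta_{\dot s}\,p^\pm$, and the following are exact triangles:
\begin{gather}
\one\oplus\Delta_z\xrightarrow{(p^+,\ p^-\Delta_z)}\Delta_{\dot s}\longrightarrow\nabla_{\dot s},\label{tri1}\\
\one\xrightarrow{(p^+,\,-p^-)}\Delta_{\dot s}\oplus\Delta_{\dot s^{-1}}
\xrightarrow{(\Delta_{\dot s}p^-,\ p^+\Delta_{\dot s^{-1}})}\Delta_{\dot s}\Delta_{\dot s^{-1}}.\label{tri2}
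\end{gather}
\item[(C5)] If $i\neq j$ and $s_iw=ws_{i'}$ is the longest element of $\langle s_i,s_j\rangle$, then $p_i^\pm\Delta_{\dot w}=\Delta_{\dot w}\,p_{i'}^\pm$.
\end{enumerate}
The isomorphisms (C2) are used as identifications. For instance, $\Delta_{\dot s^{-1}}\Delta_{\dot s}$ and $\Delta_{\dot s}\Delta_{\dot s^{-1}}$ are both identified with $\Delta_{\dot s}\Delta_z\Delta_{\dot s}$.
\end{Definition}

\begin{Theorem}\label{unique}
Any two Bruhat categories for $\tilde W$ are equivalent. The equivalence is monoidal on homotopy categories and preserves all the data of Definition \ref{def}.
\end{Theorem}

The rest of this section collects consequences of (C1)--(C4).

\begin{Lemma}\label{basic}
\begin{enumerate}
\item[(a)] Every $F\in\C$ has an increasing filtration whose $n$-th quotient is $\bigoplus_{l(x)=n}\Hom^*(\Delta_x,F)\otimes\nabla_x$.
\item[(b)] Each $\Delta_x$ is invertible, and $\nabla_x\cong\Delta_{x^{-1}}^{-1}[l(x)]$.
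\item[(c)] If $\sigma,\tau$ are letters with $\bar\sigma=\bar\tau$, then $\Hom^*(\Delta_x,\Delta_\sigma\Delta_\tau)$ lies in degree $0$, and it vanishes for $l(x)>1$.
\item[(d)] If $(x,y)$ is not reduced, then $\Delta_x\Delta_y\in\C_{<l(x)+l(y)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (C1), the $\Delta_x$ and the $\nabla_x$ are dual full exceptional collections, ordered by length. This gives (a). By \eqref{tri1} and the first relation of (C4), both $\Delta_{\dot s}\nabla_{\dot s^{-1}}$ and $\nabla_{\dot s^{-1}}\Delta_{\dot s}$ are cones of the second arrow in \eqref{tri2}. So both are $\one[1]$, and (b) follows from (C2).

In (c) we may translate by $M$ and assume $(\sigma,\tau)=(\dot s,\dot s^{-1})$. By \eqref{tri1}, the assertion holds for the first two terms of \eqref{tri2}, and the first arrow is injective on $\Hom^*(\Delta_x,\cdot)$. Hence it holds for the third term. Finally, \eqref{tri2} gives (d) when $y$ is a letter. The general case follows by multiplying by one letter at a time.
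\end{proof}

The next estimates are support conditions of half-integral perversity, of the kind introduced for real manifolds by Kashiwara \cite{Ka}.

\begin{Proposition}\label{vanish}
Let $x,y\in\tilde W$ and $d=l(y)-l(x)$.
\begin{enumerate}
\item[(a)] If $x\ne y$ and $2j\ge d$, then $\Hom^{-j}(\Delta_x,\Delta_y)=0$.
\item[(b)] If $\bar y$ lies in a subgroup generated by two simple reflections and $d\ge2$, the same holds for $2j=d-1$.
\item[(c)] If $\sum l(x_i)>0$, then $\Hom^0(\nabla_{x_1}\cdots\nabla_{x_r},\Delta_{x_1}\cdots\Delta_{x_r})=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\sigma$ be a letter, and consider $\Hom^{-j}(\Delta_x,\Delta_\sigma F)=\Hom^{-j}(\Delta_\sigma^{-1}\Delta_x,F)$. If $l(\sigma^{-1}x)<l(x)$, this is
\begin{equation}\label{down}
\Hom^{-j}(\Delta_{\sigma^{-1}x},F).
\end{equation}
Otherwise, by Lemma \ref{basic}(b) and \eqref{tri1}, the object $\Delta_\sigma^{-1}\Delta_x$ is an extension of $\Delta_{\sigma^{-1}x}[-1]$ and two objects $\Delta_{mx}$. The group then vanishes provided that the groups
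\begin{equation}\label{up}
\Hom^{-(j-1)}(\Delta_{\sigma^{-1}x},F)\quad\text{and}\quad\Hom^{-j}(\Delta_{mx},F)\quad(m\in M)
\end{equation}
vanish. In particular, by induction, $\Hom^*(\Delta_x,\Delta_y)=0$ unless $\bar x\le\bar y$.

Say that $F$ has \emph{level} $\le c$ if $\Hom^{-j}(\Delta_x,F)=0$ whenever $2j+l(x)>c$. By \eqref{down} and \eqref{up}, left multiplication by $\Delta_\sigma$ raises the level by at most one. The same holds on the right. Thus $\Delta_y$ has level $\le l(y)$.

(a) Use induction on $l(y)$, the case $l(y)=0$ being (C1). Write $\Delta_y=\Delta_\sigma\Delta_{y'}$ with $l(y')=l(y)-1$, and take $F=\Delta_{y'}$. The group \eqref{down} and the first group in \eqref{up} vanish by induction. The second group in \eqref{up} vanishes by the bound on the level.

(b) Here $d\geq3$ is odd, and we may assume $\bar x\le\bar y$. Since $d$ is odd, $\bar x$ is a prefix or a suffix of an alternating reduced word for $\bar y$. Cancelling $\Delta_x$, we reduce to $x=1$ and $y=\sigma y'\tau$, with letters $\sigma,\tau$ such that $\bar\sigma=\bar\tau$ and $l(y')=d-2$. Conjugation by $\Delta_\sigma$ identifies our group with $\Hom^{-j}(\one,\Delta_{y'}\Delta_\tau\Delta_\sigma)$. By Lemma \ref{basic}(a),(c), the object $\Delta_\tau\Delta_\sigma$ is an extension of objects $\Delta_m$ and $\nabla_\rho$, with $m\in M$ and $\bar\rho=\bar\sigma$. These contribute
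\[
\Hom^{-j}(\one,\Delta_{y'm})\quad\text{and}\quad\Hom^{-(j-1)}(\Delta_{\rho^{-1}},\Delta_{y'}).
\]
Both vanish by (a), because $\bar y'\notin\{1,\bar\sigma\}$.

(c) Write both products in terms of letters $\sigma_1,\dots,\sigma_n$. By Lemma \ref{basic}(b) the group is
\[
\Hom^{-n}(\one,\Delta_{\sigma_n^{-1}}\cdots\Delta_{\sigma_1^{-1}}\Delta_{\sigma_1}\cdots\Delta_{\sigma_n}).
\]
The product of the two middle factors has level $\le1$ by Lemma \ref{basic}(c). So the whole product has level $\le2n-1$, and the group vanishes.
\end{proof}

\begin{Corollary}\label{codim1}
Let $\bar y$ lie in a subgroup generated by two simple reflections. If $f\in\Hom^0(\partial_y,\partial_y)$ acts by zero on $\Hom^*(\Delta_v,\partial_y)$ for all $v$ of length $l(y)-1$, then $f=0$.
\end{Corollary}

\begin{proof}
Filter the target as in Lemma \ref{basic}(a). The hypothesis says that $f$ becomes zero in the top quotient. So it suffices to show that $\Hom^*(\Delta_x,\partial_y)\otimes\Hom^*(\partial_y,\nabla_x)$ vanishes in degree $0$ when $d=l(y)-l(x)\ge2$. The first factor is $\Hom^*(\Delta_x,\Delta_y)$, which lies in degrees $\ge1-d/2$ by Proposition \ref{vanish}(a),(b). For the second factor,
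\[
\Hom^i(\partial_y,\nabla_x)=\Hom^{i+1}(\nabla_y,\nabla_x)=\Hom^{i+1-d}(\Delta_{x^{-1}},\Delta_{y^{-1}}),
\]
so it lies in degrees $\ge d/2$. The product lies in degrees $\ge1$.
\end{proof}

\section{Sheaves on $K$ and on $\check K$}\label{check}

\subsection{The category $\HH(G)$}
For a point or a bounded open interval $I\subset\R$, let $\omega_I$ be its dualizing complex extended by zero. Then $R\Gamma_c(\omega_I)=k$ and $\omega_I*\omega_J=\omega_{I+J}$. If $J$ is open and $I\subset\bar J$, then $R\Gamma_c$ gives an isomorphism $\Hom^*(\omega_I,\omega_J)\cong k$. We call the morphism corresponding to $1$ \emph{canonical}. Define $p_i^+$ and $p_i^-$ as the images under $r_{i!}$ of the canonical morphisms from $\omega_{\{0\}}$ to $\omega_{(0,\pi)}$ and to $\omega_{(-\pi,0)}$.

\begin{Proposition}\label{side1}
$\HH(G)$ is a Bruhat category for $\tilde W$.
\end{Proposition}

\begin{proof}
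The $\nabla_x$ lie in $\HH(G)$ by $N$-equivariance, and (C1) holds because the cells are contractible. The diffeomorphisms $C_x\times C_y\to C_{xy}$ give (C2). Conjugation by $m$ replaces $\theta$ by $\alpha_i(m)\theta$, which gives (C3).

The functor $r_{i!}$ is monoidal, so (C4) can be checked on $\R$. Both sides of its first relation are canonical morphisms. The two triangles come from the exact sequences
\begin{gather*}
0\to k_{(0,\pi)}\to k_{[0,\pi]}\to k_{\{0,\pi\}}\to0,\\
0\to k_{(0,\pi)}\oplus k_{(-\pi,0)}\to k_{(-\pi,\pi)}\to k_{\{0\}}\to0 .
\end{gather*}
As in Lemma \ref{basic}(d), it follows that $\HH(G)$ is closed under convolution.

Both morphisms in (C5) are direct images from the simply connected cover of the derived group. So we may assume $z_{i'}\ne1$. By Lemma \ref{basic}(b) and \eqref{tri1}, the space containing them is then one-dimensional. Both induce the identity of $k$ on global sections, so they are equal.
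\end{proof}

\subsection{The category $\HH^{\rm eq}(\check G)$}
In this subsection $\Delta$ and $p_i^\pm$ refer to $\HH(\check G)$. We regard $p_i^\pm$ as morphisms $\one\to D_{s_i}$, or equivalently as morphisms of right modules $\check\Lambda\to D_{s_i}$. Define
\begin{equation}\label{fourier}
\check p_i^+=p_i^++p_i^-,\qquad \check p_i^-=p_i^+-p_i^-.
\end{equation}
Conjugation by $\check m$ fixes or interchanges $p_i^+$ and $p_i^-$, according to the sign $\check\alpha_i(\check m)=\langle z_i,\check m\rangle$. Since $\dot s_i^{-1}=z_i\dot s_i$, it follows that $\check p_i^\pm$ is a morphism of bimodules $\check\Lambda\to\check\Delta_{\dot s_i^{\pm1}}$.

\begin{Proposition}\label{side2}
With $\check\Delta_x$, $\check\nabla_x$ and $\check p_i^\pm$, the category $\HH^{\rm eq}(\check G)$ is a Bruhat category for the group $\tilde W$ of $G$.
\end{Proposition}

\begin{proof}
An equivariant complex on the stratum $w$ is a complex of representations of $\check M$, hence a sum of shifted characters. Together with \eqref{stalk} this gives (C1).

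Let $x=m\dot w$ and $y=m'\dot w'$. The product $\check\Delta_x\check\Delta_y$ is the free right module on $\Delta_{\dot w}\Delta_{\dot w'}$. Its left action is the natural one multiplied by the character $m\,w(m')$. If $(x,y)$ is reduced, then $xy=m\,w(m')\,\dot w\dot w'$. So (C2) for $\HH(\check G)$, applied to the generators, gives (C2).

Apart from the two triangles, the remaining conditions are equalities of morphisms of free right modules. They can be tested on generators. Since $p_i^-$ takes values in $\Delta_{\dot s_i}\Delta_{\check z_i}$ and $\langle m,\check z_i\rangle=\alpha_i(m)$, we have on the generator $\Delta_{\dot w}$ of $\check\Delta_x$
\begin{equation}\label{gen}
\check\Delta_x\,\check p_i^\pm=\Delta_{\dot w}p_i^+\pm\Delta_{\dot w}p_i^-,\qquad
\check p_i^\pm\check\Delta_x=p_i^+\Delta_{\dot w}\pm\alpha_i(m)\,p_i^-\Delta_{\dot w}.
\end{equation}
Taking $w=1$ gives (C3). Taking $m=1$, we deduce (C5) and the first relation of (C4) from the same relations in $\HH(\check G)$.

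Exactness of the triangles can be checked after forgetting the left action. Convolve \eqref{tri1} and \eqref{tri2} for $\HH(\check G)$ on the right with $\check\Lambda$. The first says that the pair $(p^+,p^-)$ identifies $\check\Lambda\oplus\check\Lambda$ with the fibre of $D_s\to\nabla_{\dot s}\check\Lambda$. The second says that the Koszul complex
\[
\check\Lambda\to D_s\oplus D_s\to\Delta_{\dot s}\Delta_{\dot s}\check\Lambda
\]
of this pair is an exact triangle. By \eqref{gen} and $\alpha_i(z_i)=1$, we need the same two statements for the pair $(\check p^+,\check p^-)$. They hold because the substitution \eqref{fourier} is invertible over $k$.
\end{proof}

\subsection{The duality}
We now deduce the first two theorems from Theorem \ref{unique}.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{unique} to Propositions \ref{side1} and \ref{side2}. The statement on stalks follows from \eqref{stalk}.
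\end{proof}

\begin{proof}[Proof of Theorem \ref{flags}]
The algebras involved are separable, so their modules may be formed in the triangulated categories \cite{Ba}. Thus $\Phi$ identifies $\mathcal D(\B)$ with the right modules over $\Phi(\Lambda)=\bigoplus_m\check\Delta_m$ in $\HH^{\rm eq}(\check G)$. As an algebra in $\HH(\check G)$, this is the $\check M$-graded algebra $k[\check M]\rtimes M\cong{\rm End}(k[\check M])$. By Morita equivalence, these modules are the left $\check\Lambda$-modules, that is, the sheaves on $\check M\backslash\check K$. Under this equivalence $\Delta_{\dot w}*\Lambda$ goes to $D_w$, and translation by $m$ multiplies the left action by $\langle m,\cdot\rangle$. Inversion identifies $\check M\backslash\check K$ with $\check\B$. This proves the first part.

Let $\Delta_w^\B$ be the standard object of the cell $w$ in $\B$. Then
\begin{align*}
\Hom^*(\Delta_v^\B,\Delta_w^\B)&=\bigoplus_m\Hom^*(\Delta_{\dot v},\Delta_{m\dot w})\\
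&\cong\bigoplus_m\Hom^*(\check\Delta_{\dot v},\check\Delta_{m\dot w})=\Hom^*(\Delta_v^{\check\B},\Delta_w^{\check\B}).
\end{align*}
The opposite cell $N^*\dot vB/B$ is a transversal slice to the cell $v$, and a one-parameter subgroup of $A$ contracts it to $\dot vB$. The costalk of a conic complex at the origin is its cohomology with compact supports \cite[\S3.7]{KS}. So the first group is $H_c^{*+l(w)-l(v)}(R_{v,w})$. A transversal intersection of two cells is orientable, so this equals $H_{-*}(R_{v,w})$. The same applies to $\check G$.
\end{proof}

\section{Proof of Theorem \ref{unique}}\label{proof}

Let $\C$ and $\C'$ be Bruhat categories, and mark the data of $\C'$ with primes. We build $\Phi:\C\to\C'$ by induction on length. The reduction to rank two through factorizations of Weyl group elements follows the pattern of \cite{De,TT}. Here Proposition \ref{vanish}(c) makes all higher coherences unnecessary.

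\subsection{Extension over a cell}
For a sequence $\x=(x_1,\dots,x_r)$ put $l(\x)=\sum l(x_i)$. Let $\Delta_\x\to\nabla_\x$ be the external product of the arrows $\Delta_{x_i}\to\nabla_{x_i}$ in $\C^{\otimes r}$, and let $\partial_\x$ be its fibre. Write $\y\le\x$ if for every $i$ either $y_i=x_i$ or $l(y_i)<l(x_i)$. For a downward closed set $\Sigma$ of sequences, let $\langle\Sigma\rangle$ be the subcategory generated by the $\Delta_\y$, or equivalently by the $\nabla_\y$, with $\y\in\Sigma$.

Let $\x$ be maximal in $\Sigma$, and put $\Sigma'=\Sigma\setminus\{\x\}$. By (C1) we have $\partial_\x\in\langle\Sigma'\rangle$, and for $F\in\langle\Sigma'\rangle$
\[
{\rm End}^*(\Delta_\x)=k,\qquad\Hom^*(\Delta_\x,F)=0,\qquad\Hom^*(F,\partial_\x)=\Hom^*(F,\Delta_\x).
\]
So $\langle\Sigma\rangle$ is obtained from $\langle\Sigma'\rangle$ by freely adjoining an object $\Delta_\x$ and an arrow $\partial_\x\to\Delta_\x$. We use this in two ways.
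\begin{enumerate}
\item[(E1)] To extend a functor $P$ from $\langle\Sigma'\rangle$ to $\langle\Sigma\rangle$ is to choose an object and a morphism to it from $P\partial_\x$.
\item[(E2)] Let $P,Q$ be functors on $\langle\Sigma\rangle$, and $\gamma$ a natural transformation between their restrictions. Then $\gamma$ extends with a prescribed value on $\Delta_\x$ if and only if the square
\begin{equation}\label{square}
\begin{CD}P\partial_\x@>>>P\Delta_\x\\ @V{\gamma}VV @VVV\\ Q\partial_\x@>>>Q\Delta_\x\end{CD}
\end{equation}
commutes. Up to homotopy, two extensions differ by the image of an element of $\Hom^0(P\nabla_\x,Q\Delta_\x)$.
\end{enumerate}

\subsection{Good sequences}
Call $\Phi:\C_{\le n}\to\C'$ \emph{cellular} if $\Phi\Delta_x=\Delta'_x$ and $\Phi$ takes $\Delta_x\to\nabla_x$ to an arrow isomorphic to $\Delta'_x\to\nabla'_x$. Such a functor is bijective on all $\Hom^*(\Delta_x,\nabla_y)$, so it is an equivalence onto $\C'_{\le n}$. On the part of $\C^{\otimes r}$ of length $\le n$ we then have two functors,
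\[
P(F_1\boxtimes\dots\boxtimes F_r)=\Phi(F_1\cdots F_r),\qquad Q(F_1\boxtimes\dots\boxtimes F_r)=\Phi(F_1)\cdots\Phi(F_r).
\]
If $\x$ is reduced with product $y$, then (C2) identifies both $P\Delta_\x$ and $Q\Delta_\x$ with $\Delta'_y$.

\begin{Definition}
An isomorphism $\gamma:P\to Q$ on $\langle\Sigma\rangle$ is \emph{normalized} if it is the identity on $\Delta_\x$ for every reduced $\x\in\Sigma$. A sequence $\x$ is \emph{good} if a normalized isomorphism exists for $\Sigma=\{\y\le\x\}$.
\end{Definition}

A normalized isomorphism is unique up to homotopy. Indeed it is prescribed in length zero, and its extension over each further cell is unique by (E2) and Proposition \ref{vanish}(c). Adding one cell at a time, we conclude that it exists on $\langle\Sigma\rangle$ as soon as every $\x\in\Sigma$ is good.

\begin{Lemma}\label{merge}
Suppose that all sequences of length $<n$ are good. Let $l(\x)=n$, and suppose that the pair $(x_i,x_{i+1})$ is good.
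\begin{enumerate}
\item[(a)] If this pair is not reduced, then $\x$ is good.
\item[(b)] If it is reduced, then $\x$ is good if and only if $\x'=(\dots,x_ix_{i+1},\dots)$ is good.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mu:\C^{\otimes r}\to\C^{\otimes(r-1)}$ multiply the factors $i$ and $i+1$. On $\langle\y\le\x\rangle$ we have $P\cong P\mu$, and also $Q\cong Q\mu$ because the pair is good. By the associativity in (C2), normalized isomorphisms pull back along $\mu$ to normalized isomorphisms. In case (a), $\mu$ takes values in length $<n$ by Lemma \ref{basic}(d), and we are done. In case (b), $\mu$ takes $\partial_\x\to\Delta_\x$ to $\partial_{\x'}\to\Delta_{\x'}$. By uniqueness, the squares \eqref{square} for $\x$ and $\x'$ coincide. Also $\x$ is reduced exactly when $\x'$ is.
\end{proof}

\subsection{The induction}
We construct a cellular functor on $\C_{\le n}$ for which all sequences of length $\le n$ are good. For $n=0$ this is clear, because $\C_{\le0}$ is a sum of copies of the derived category of $k$.

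Let $n=1$. By \eqref{tri1} and (E1), we can define $\Phi$ by $\Phi(p_i^\pm\Delta_m)=p_i'^{\pm}\Delta'_m$. The pairs $(\sigma,m)$ are good by construction, and the pairs $(m,\sigma)$ are good by (C3). Lemma \ref{merge} covers the longer sequences.

Now let $n\ge2$. For each $y$ of length $n$ choose a reduced pair $\y=(y_1,y_2)$ with product $y$ and with both lengths positive. Extend $\Phi$ by (E1), using the morphism
\[
\Phi\partial_y\cong P\partial_\y\xrightarrow{\ \gamma\ }Q\partial_\y\longrightarrow Q\Delta_\y\cong\Delta'_y .
\]
The extension is cellular, and the chosen pairs are good.

Call a sequence of $n$ letters a \emph{word}. By Lemma \ref{merge}(b), the following operations do not affect whether a sequence is good: splitting an entry of length $n$ into its chosen pair, and splitting or merging reduced blocks of length $<n$. So it suffices to show that all words are good. The same operations let us move elements of $M$ between letters, and apply a braid move to a proper subword.

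By a theorem of Tits \cite[Theorem 3.3.1]{BB}, two reduced words for an element of $W$ are connected by braid moves. Moreover, braid moves turn a non-reduced word into one with two equal adjacent letters. In the first situation we reach a word which refines a chosen pair. In the second, Lemma \ref{merge}(a) applies if $n>2$. Two cases are left.

\smallskip
\emph{Case 1: $n=2$ and $\x=(\sigma,\tau)$ with $\bar\sigma=\bar\tau$.} If such a pair is good, then so are $(m,\sigma,\tau,m')$ and $(m\sigma,\tau m')$, by Lemma \ref{merge}. So we may take $\x=(\dot s,\dot s^{-1})$.

By \eqref{tri1}, $\partial_\x$ is built from the vertices and edges of a square. It is the cone of a morphism from four standard objects of length $0$ to four of length $1$. We have $\Hom^{-1}(\Delta'_m,Q\Delta_\x)=0$ by Lemma \ref{basic}(c). So the commutativity of \eqref{square} can be tested on the edges. After multiplication, the four edge morphisms into $\Delta_{\dot s}\Delta_{\dot s^{-1}}$ are
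\[
\Delta_{\dot s}\,p^-,\qquad p^+\Delta_{\dot s^{-1}},\qquad p^-\Delta_z\Delta_{\dot s^{-1}},\qquad \Delta_{\dot s}\,p^+\Delta_z .
\]
By (C4), the last two equal the first two, both in $\C$ and in $\C'$. Now $\Phi$ takes the first arrow of \eqref{tri2} to its counterpart in $\C'$. Passing to cones gives an isomorphism $P\Delta_\x\to Q\Delta_\x$ compatible with the first two edges. Hence $\x$ is good.

\smallskip
\emph{Case 2: the word is reduced, and its product $y$ lies over the longest element of $\langle s_i,s_j\rangle$.} By the operations above, it suffices to treat the two sequences
\[
\x_1=(m,\dot s_i,\dot s_j,\dots),\qquad \x_2=(m,\dot s_j,\dot s_i,\dots)
\]
with product $y$. One of them is good. The normalized isomorphism in length $<n$ gives, for $\nu=1,2$, an isomorphism
\[
\gamma_\nu:\Phi\partial_y\cong P\partial_{\x_\nu}\longrightarrow Q\partial_{\x_\nu}\cong\partial'_y .
\]
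By (E2) it is enough to prove $\gamma_1=\gamma_2$.

Let $l(v)=n-1$. The space $\Hom^*(\Delta_v,\partial_y)=\Hom^*(\Delta_v,\Delta_y)$ is zero unless $\bar v$ arises by deleting the first or the last letter of $\x_1$. By invertibility and \eqref{tri1}, it is spanned by morphisms $f$ which insert that letter by means of $p^+$ or $p^-\Delta_z$. Let $f'$ be the corresponding morphism in $\C'$. By (C5), the same $f$ and $f'$ insert the last, respectively the first, letter of $\x_2$. Naturality and normalization of $\gamma$ give $\gamma_\nu\circ\Phi(f)=f'$ for both values of $\nu$. So $\gamma_2\gamma_1^{-1}-1$ kills every $f'$. It is therefore zero, by Corollary \ref{codim1}.

\smallskip
This completes the induction and gives an equivalence $\Phi:\C\to\C'$. The normalized isomorphism for $r=2$ is a natural isomorphism $\Phi(FF')\cong\Phi(F)\Phi(F')$. It is unital and associative, by the uniqueness of normalized isomorphisms for $r=1$ and $r=3$. The data of Definition \ref{def} are preserved by construction. \qed

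\section{Homology of $\check K$ and the Toda lattice}\label{toda}

We use the notation of Section \ref{pot}, and all $a_i$ are non-zero. Since $G$ is adjoint, $M$ acts simply transitively on the signs of $a$, by $(ma)_i=\alpha_i(m)a_i$. Since $\check G$ is simply connected as an algebraic group, $\check K$ is connected and $\check z_i\ne1$.

\subsection{Morse theory of the potential}
Part (a) below is the known description of the critical points \cite{Gi,Ri}. We include its proof because it also controls $\F_{a,\lambda}$ at infinity.

\begin{Proposition}\label{morse}
\begin{enumerate}
\item[(a)] The critical points of $\F_{a,\lambda}$ on $R$ correspond, with multiplicities, to the real solutions of \eqref{iso}.
\item[(b)] There is a complete metric on $R$ for which $|d\F_{a,\lambda}|$ is bounded away from zero outside a compact set.
\item[(c)] For $c\gg0$, the group $H_*(R,\{\F_{a,\lambda}<-c\})$ depends only on the signs of the $a_i$.
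\end{enumerate}
\end{Proposition}

\begin{proof}
For $x=gB\in\B$ put $E_x=\Ad(g)\mathfrak b\cap(\mathfrak n\oplus\mathfrak n^*)$. Its orthogonal is the direct sum $\Ad(g)\mathfrak n\oplus\mathfrak h$. So $E$ is a vector bundle on the compact manifold $\B$. On $R$, the form $du\,u^{-1}-dv\,v^{-1}$ identifies the tangent bundle with $E$. Differentiating $v^{-1}u\dot w_*$, we find
\begin{equation}\label{dF}
d\F_{a,\lambda}(\eta)=(e+f_a-\Ad(g)\lambda,\ \eta),\qquad\eta\in E_x .
\end{equation}
The right side defines a section of $E^*$ over all of $\B$. It vanishes at $x$ exactly when some $L=e+b+f_a$, necessarily unique, lies in $\Ad(g)(\lambda+\mathfrak n)$.

Such a point $x$ lies in $R$. Indeed, if $x=u\dot wB$ with $u\in N$, then $\Ad(u^{-1})L$ lies in $f_a+\mathfrak b$ and in $\Ad(\dot w)\mathfrak b$. This forces $w=w_*$. In the same way $x=vB$ with $v\in N^*$, and the condition becomes $L=\Ad(v)(e+\lambda)$. By Kostant's theorem \cite[Theorem 1.2]{Kos}, the map $v\mapsto\Ad(v)(e+\lambda)$ is an isomorphism from $N^*$ onto the subscheme of $e+\mathfrak h+\mathfrak n^*$ given by $I_j=I_j(\lambda)$. This identifies the critical scheme with the scheme \eqref{iso}, and proves (a).

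The map $x\mapsto(u,v)$ embeds $R$ as a closed submanifold of $N\times N^*$. A right-invariant metric on this group induces a complete metric on $R$, which extends to a metric on the bundle $E$ over $\B$. So (b) follows from compactness.

For (c), let $\F_s$, $0\le s\le1$, correspond to a linear path of parameters with constant signs. The bound in (b) is uniform in $s$. By \eqref{dF}, the function $\partial_s\F_s$ has bounded differential, so it grows at most linearly. Choose a smooth function $\chi$ on $R$ which vanishes near all critical points of all $\F_s$ and equals $1$ outside a compact set. The vector field
\[
-\chi\,(\partial_s\F_s)\,{\rm grad}\,\F_s\,/\,|d\F_s|^2
\]
has at most linear growth, so its flow $\phi_s$ exists for $0\le s\le1$. The derivative of $\F_s$ along this flow is $(1-\chi)\partial_s\F_s$, which is bounded. Hence $\F_1\circ\phi_1-\F_0$ is bounded. By (b), the relative homology of each function is independent of large $c$, and (c) follows.
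\end{proof}

\subsection{The sheaf which becomes constant}
Let $\psi:N\to\R$ be an additive character which is non-trivial on every simple root subgroup. Let $\W_\psi$ be the constant sheaf, extended by zero, on
\[
\{(u\dot w_*AN,\ t)\ :\ u\in N,\ \psi(u)+t\ge0\}\subset K\times\R .
\]
Let $j$ denote the inclusion of $\R$ in $(-\infty,+\infty]$, in one or several variables, and put
\[
\T_\psi=(j_*\W_\psi)|_{t=+\infty}.
\]
The extra variable $t$ is the device of \cite{Ta}. The limit is a real analogue of the nearby cycles construction of the big projective object in \cite{Ca}.

The sheaf $\W_\psi$ is equivariant for the action $u\cdot(x,t)=(ux,t-\psi(u))$ of $N$. Hence $\T_\psi\in\HH(G)$. Its stalk is $k$ on $C_{\dot w_*}$, and is zero on the other open cells. Let $\iota$ denote pull-back by the inversion of $K$. It reverses convolution and interchanges $p_i^+$ and $p_i^-$.

\begin{Proposition}\label{constant}
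As complexes on $\check K$, both $\Phi(\T_\psi)$ and $\Phi(\iota\T_\psi)$ are isomorphic to the constant sheaf $k$.
\end{Proposition}

\begin{proof}
Fix $i$, and consider a circle $x\,r_i(\R)\subset K$ which meets $C_{\dot w_*}$. The intersection is an arc $u\dot w_*\exp(\tau e_{-\alpha_i})AN$, $\tau\in\R$. It has length $\pi$ in the angle $\theta$, and $\tau$ increases with $\theta$. On this arc the character equals $\psi(u)+c_i\tau$, where $c_i\ne0$ does not depend on the circle. So for fixed $t$, the restriction of $\W_\psi$ to the circle is the direct image of a sheaf $k_I$ on $\R$, with $I$ a half-open interval of length less than $\pi$.

If $c_i>0$, then $I$ is closed on the left, and $k_I*\omega_{(0,\pi)}=k_{I+\pi}$. If $c_i<0$, then $I$ is closed on the right, and $k_I*\omega_{(-\pi,0)}=k_{I-\pi}$. The intervals $I\pm\pi$ are disjoint from $I$. So for one choice of sign, $\W_\psi*p_i^\pm$ is a morphism of sheaves which vanishes on all stalks. The limit $t\to+\infty$ commutes with convolution, by the K\"unneth formula and properness. Hence $\T_\psi*p_i^\pm=0$ for this sign.

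Let $X=\Phi(\T_\psi)$, and let $Z$ be the cone of $\check p_i^\pm$. Then $X\otimes_{\check\Lambda}\check p_i^\pm=0$. So $X[1]$ is a summand of $X\otimes_{\check\Lambda}Z$, and hence of $X*Z$. The circle $S_i=\check r_i(\R)$ has two vertices and two edges. By \eqref{fourier}, $Z[-1]$ restricts to a local system of rank one on $S_i$, glued by the same sign at both vertices. It is therefore constant on $S_i$. Thus $Z$ is a sum of $\check M$-translates of $k_{S_i}[1]$, and $X*Z$ is pulled back from $\check K/S_i$. Since $S_i$ is connected, the cohomology sheaves of $X$ are also pulled back from $\check K/S_i$.

The circles $S_i$ generate $\check K$, so the open set on which these sheaves are locally constant is all of $\check K$. The same circles generate $\pi_1(\check K)$, as follows from the presentation of $\pi_1(\check\B)$ in \cite{Wi}. So the sheaves are constant. By Theorem \ref{main}, the stalk $X_{\dot w_*}$ is $k$ in degree $0$. Hence $X\cong k$. The proof for $\iota\T_\psi$ is the same, with left and right interchanged.
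\end{proof}

\subsection{The homology of the potential}
Put $\T=\T_{\xi_a}$ and $\T'=\T_{\psi'}$, where $\psi'(\dot w_*v\dot w_*^{-1})=\zeta(v)$. Define
\[
Y=\T*\Lambda*\iota\T'\in\HH(G).
\]

\begin{Proposition}\label{pairing}
For $m\in M$ and $c\gg0$, we have $R\Gamma_c(\{\F_{ma,0}\ge-2c\},k)\cong Y_{m\dot w_*^{-1}}$.
\end{Proposition}

\begin{proof}
Replacing $a$ by $ma$ replaces $\T$ by $\Delta_m*\T*\Delta_{w_*(m)}$, and so replaces $Y$ by $\Delta_m*Y$. We may therefore take $m=1$, and we write $\xi=\xi_a$.

A one-parameter subgroup of $A$ acts on $R$ with $(\xi,\zeta)\mapsto(s\xi,s^{-1}\zeta)$, $s>0$. Remove from $\{\xi+\zeta\ge-2c\}$ the closed subset $\{\xi\ge-c,\ \zeta\ge-c\}$. What remains is the disjoint union of the part where $\xi<-c$ and the part where $\zeta<-c$. The first part meets an orbit with $\xi\zeta=q$ in the set
\[
\xi<-c,\qquad(\xi+c)^2\le c^2-q ,
\]
which is empty or a half-open interval. Projecting to $\{\xi=-1\}$, we see that this part has no cohomology with compact supports. The same holds for the second part. So we must compute $R\Gamma_c(\{\xi\ge-c,\ \zeta\ge-c\},k)$.

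Put $\W=\W_\xi$. Let $\W^*$ be the constant sheaf on
\[
\{(vmAN,\ t)\ :\ v\in N^*,\ m\in M,\ \zeta(v)+t\ge0\}.
\]
It is $N^*$-equivariant, and it is the left translate of $\W_{\psi'}*\Lambda$ by $\dot w_*^{-1}$. Its limit $\T^*$ is the same translate of $\T'*\Lambda$. Hence
\[
R\Gamma(K,\T\otimes\T^*)=Y_{\dot w_*^{-1}}.
\]
Form $\W\otimes\W^*$ on $K\times\R^2$, using one variable $t_\nu$ for each factor, and let $\mathcal S$ be its direct image on $\R^2$. The stalk of $\mathcal S$ at $(t_1,t_2)$ is $R\Gamma_c(\{\xi\ge-t_1,\ \zeta\ge-t_2\},k)$. By the scaling action, on the positive quadrant $\mathcal S$ is pulled back by $t_1t_2$ from a semialgebraically constructible complex on the half-line. So $\mathcal S$ is constant for large $t_1,t_2$. Its stalk at $(c,c)$ is thus the stalk of $j_*\mathcal S$ at $(+\infty,+\infty)$.

Since $K$ is compact, it remains to show that $j_*(\W\otimes\W^*)\cong j_*\W\otimes j_*\W^*$. We have $\mathfrak n+\mathfrak n^*+\Ad(g)\mathfrak b=\mathfrak g$ for all $g$, because the orthogonal $\mathfrak h\cap\Ad(g)\mathfrak n$ is zero. Hence
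\[
(u,v,x,t_1,t_2)\longmapsto(u\cdot(x,t_1),\ v\cdot(x,t_2))
\]
is a topological submersion from $N\times N^*\times K\times(-\infty,+\infty]^2$ to $(K\times(-\infty,+\infty])^2$. By equivariance, it pulls $\W\boxtimes\W^*$ back to $k\boxtimes(\W\otimes\W^*)$. The functor $j_*$ commutes with this pull-back and with $\boxtimes$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mirror}]
By Proposition \ref{morse}(c) we may take $\lambda=0$ in the first assertion. Fix $a$ with all $a_i<0$. As a bimodule, $\Phi(\Lambda)=\bigoplus_m\check\Delta_m$ is isomorphic to $\check\Lambda*\check\Lambda$. So by Proposition \ref{constant},
\[
\Phi(Y)\cong\Phi(\T)*\Phi(\iota\T')\cong k_{\check K}*k_{\check K}.
\]
Take the stalk at $\dot w_*$. Theorem \ref{main} and Proposition \ref{pairing} give
\[
\bigoplus_{m\in M}H_c^*(\{\F_{ma,0}\ge-c\})\cong H^*(\check K).
\]
Both $R$ and $\check K$ are orientable of dimension $l(w_*)$. By Poincar\'e duality,
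\[
\bigoplus_{m\in M}H_*(R,\{\F_{ma,0}<-c\})\cong H_*(\check K).
\]
A nilpotent Jacobi element with off-diagonal part $a'$ satisfies
\[
(b,b)+2\sum a'_i\,(e_{\alpha_i},e_{-\alpha_i})=0,
\]
and $(e_{\alpha_i},e_{-\alpha_i})>0$. This has no real solution if one $a'_i$ is positive and large compared with the others. By Proposition \ref{morse}, the summands with $m\ne1$ vanish. This proves the first assertion.

By Proposition \ref{morse}(b), the Morse inequalities hold for $\F_{a,\lambda}$ and the pair $(R,\{\F_{a,\lambda}<-c\})$. A critical point of multiplicity $\mu$ can be perturbed locally into at most $\mu$ non-degenerate real ones. The other assertions follow, since $\dim H_*(\check K;\mathbb Q)=2^g$.
\end{proof}

\begin{Remark}
The incidence graphs of \cite{CK} appear at the chain level. Filter $\T$ by Bruhat cells. Since $\Phi$ respects this filtration, the stalk $Y_{m\dot w_*^{-1}}$ is computed by one $\check M$-isotypic part of the cellular complex of $\check K$. This is the Bruhat complex of $\check\B$ with coefficients in the local system $mm_0$, for some fixed $m_0$. The proof above shows that $m_0=1$. Thus the Toda signs $\epsilon_i=-\alpha_i(m)$ correspond to the local system $m$, which is the rule found in \cite{CK}.
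\end{Remark}

\begin{Example}\label{sharp}
Let $\mathfrak g=\mathfrak{sl}(n;\R)$, so that $\check K=SO(n)$ and $g=\lfloor n/2\rfloor$. The bound $2^g$ is attained for $\lambda=0$ and $|a_1|\gg|a_2|\gg\cdots$. To see this, let $b_1,\dots,b_n$ be the diagonal entries, and let $\chi_j$ be the characteristic polynomial of the upper $j\times j$ block. The equation is
\[
(x-b_n)\chi_{n-1}(x)=x^n+a_{n-1}\chi_{n-2}(x).
\]
As $a_{n-1}\to0$, real solutions tend to points $(b',0)$, where $b'$ is a real solution of size $n-1$. By induction, $b'$ is simple. Divide the right side by $x-b_n$. By the implicit function theorem, the quotient determines $b'$ in terms of $b_n$ and $a_{n-1}$. The remainder gives
\[
b_n^n=-a_{n-1}\chi_{n-2}(b_n).
\]
At the limit point $\chi_{n-2}(0)\ne0$, since consecutive $\chi_j$ are coprime. So there is one real root for odd $n$, there are at most two for even $n$, and they are simple. This gives at most $2^{\lfloor n/2\rfloor}$ real solutions, and by Theorem \ref{mirror} exactly that many.
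\end{Example}

\end{document}
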